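# Multiple mixing for nilpotent groups of automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schmidt and Ward proved in 1993 that every mixing action of $\mathbb Z^d$ by automorphisms of a compact connected abelian group is mixing of all orders. We prove this for every finitely generated virtually nilpotent acting group and every compact connected group. We show that it fails for polycyclic acting groups. Among finitely generated metabelian groups, it holds exactly for the virtually nilpotent ones. The main step reduces multiple mixing for a nilpotent group to multiple mixing for its abelian subgroups. It resembles Osipov and Parshin's analysis of induced representations of the discrete Heisenberg group.

## 1. Introduction

Acting groups are countable. Compact groups are metrizable and carry Haar measure, and all actions on them are by continuous automorphisms.

A sequence of tuples $(g_1(n),\dots,g_r(n))\in\Gamma^r$ *diverges* if, for $i\ne j$, the element $g_i(n)^{-1}g_j(n)$ eventually leaves every finite set. An action of $\Gamma$ on $X$ is *$r$-mixing* if
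$$\int_X\prod_{i=1}^r f_i(g_i(n)^{-1}x)\,dx\longrightarrow\prod_{i=1}^r\int_Xf_i$$
for all divergent sequences and all $f_i\in L^\infty(X)$. *Mixing* means 2-mixing.

Say that $\Gamma$ has **property SW** if every mixing action of $\Gamma$ on a compact connected abelian group is mixing of all orders. We study the question of whether this property extends beyond abelian groups.

### Previous results

- Rokhlin [Ro] proved that $\mathbb Z$ has SW. A recent preprint [OA] announces that every mixing measure-preserving $\mathbb Z$-action is mixing of all orders. For $\mathbb Z^2$ this is false, by Ledrappier's example on a disconnected compact group [Le].
- Schmidt and Ward [SW] proved that $\mathbb Z^d$ has SW. Gorodnik and Spatzier [GS] proved the analogue for commuting automorphisms of nilmanifolds.
- Miles and Ward [MW] treated torsion-free abelian groups of finite rank, for cyclic dual modules with radical annihilator. They also showed that $\mathbb Q_{>0}^\times$ fails SW.
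- Noncommuting automorphisms of finite-dimensional groups were studied by Bhattacharya [Bh] and by Bergelson and Gorodnik [BeG]. Nonabelian free groups fail SW. In finite dimension, mixing solvable groups of automorphisms are virtually abelian [BeG, Lemma 4.4].
- For amenable groups, completely positive entropy implies mixing of all orders [RW]. This says nothing about actions of zero entropy.

For the discrete Heisenberg group, the results surveyed by Lind and Schmidt [LS, §4] concern 2-mixing only. To my knowledge, SW had not been decided for any polycyclic group that is not virtually abelian.

### New results

The *rank* of a nilpotent group is the sum of $\dim_{\mathbb Q}(F\otimes\mathbb Q)$ over the factors $F$ of a central series.

**Theorem 1.** *Suppose $\Gamma$ has a finite-index subgroup that is torsion-free nilpotent of finite rank. Then every mixing action of $\Gamma$ on a compact connected group, abelian or not, is mixing of all orders.*

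This covers all finitely generated virtually nilpotent groups, as well as groups such as $\mathrm{UT}_d(\mathbb Q)$. For abelian $X$ we obtain a complete criterion without assuming connectedness. Write $M[p]=\{m\in M:pm=0\}$.

**Theorem 2.** *Let a torsion-free nilpotent group $\Gamma$ of finite rank act on a compact abelian group with dual module $M$. The following are equivalent.*

1. *The action is mixing of all orders.*
2. *Its restriction to every abelian subgroup is mixing of all orders.*
3. *The action is mixing, and $M[p]$ is a torsion-free $\mathbb F_pA$-module for every prime $p$ and every abelian $A\le\Gamma$.*

For example, Ledrappier's three-dot system becomes mixing of all orders when $\mathbb Z^2$ is replaced by the Heisenberg group (Corollary 4.2).

**Theorem 3.** *Let $\tau$ be an automorphism of an abelian group $A\neq1$ whose only periodic element is the identity. Suppose $\Gamma$ contains $A\rtimes_\tau\mathbb Z$. Then $\Gamma$ has an action on a compact connected abelian group that is mixing but not 4-mixing.*

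*If $A$ is torsion-free, then for each $k\ge1$ there is an action on such a group that is $(k+1)$-mixing but not $(2k+2)$-mixing.*

Thus SW fails for the polycyclic group $\mathbb Z^2\rtimes\mathbb Z$ defined by a hyperbolic matrix, for $BS(1,n)$ with $n\geq 2$, and for the lamplighter group.

**Theorem 4.**

- **(a)** *A torsion-free nilpotent group has SW if and only if it has finite rank.*
- **(b)** *Let $\Gamma$ be finitely generated, with an abelian normal subgroup whose quotient is virtually nilpotent. Then $\Gamma$ has SW if and only if it is virtually nilpotent.*
- **(c)** *A finitely generated linear or virtually solvable group is virtually nilpotent if and only if all its quotients, itself included, have SW.*

### Method

Osipov and Parshin [OP] study translates, under the discrete Heisenberg group, of distributions on a two-dimensional local field. They map an induced module onto the span of the translates by a map $\beta$. Different translates of an eigenvector have different weights under a subgroup, so every nonzero submodule of the module induced from an eigenline contains that line. They use this to prove that $\beta$ is injective on that module.

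Our argument has a similar shape, with an ultrapower of the dual module in place of the distribution space. Injectivity of $\beta$ is then exactly mixing of all orders. Weight vectors need not exist, so we distinguish the translates by their mixing properties, which are known by induction on the rank. We also use Mackey's restriction formula and, as in [BG], induction along a subnormal series. The Diophantine input is needed only for abelian groups.

## 2. Divergent relations

A $\Gamma$-module is a left $\mathbb Z\Gamma$-module, of any cardinality. For $H\le\Gamma$ put $\operatorname{ind}_H^\Gamma U=\mathbb Z\Gamma\otimes_{\mathbb ZH}U$.

A *divergent relation of length $r$* in $M$ is an identity
$$g_1(n)m_1+\dots+g_r(n)m_r=0\qquad\text{for all }n,\tag{1}$$
where the $m_i$ are fixed nonzero elements and the sequence of tuples diverges. Let $\ell(M)\in\{2,3,\dots,\infty\}$ be the least length of such a relation. Call $M$ **good** if $\ell(M)=\infty$.

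We use the standard dictionary between a compact abelian group $X$ and its dual $M$ (see [S]).

- $X$ is connected if and only if $M$ is torsion-free over $\mathbb Z$.
- The action is $r$-mixing if and only if $\ell(M)>r$. This follows from orthogonality of characters and density of their span.
- In particular, the action is mixing if and only if all nonzero elements of $M$ have finite stabilizers.

**Lemma 2.1.**

- **(a)** *Submodules, direct sums, and restrictions to subgroups of good modules are good.*
- **(b)** $\ell(\operatorname{ind}_H^\Gamma U)=\ell(U)$.
- **(c)** *A module that is good over a finite-index subgroup $H$ is good.*

*Proof.* (a) For direct sums, project (1) to a summand in which $m_1$ has a nonzero component, and discard zero terms. The other assertions are immediate.

(b) A relation in $U$ is also a relation in the induced module. Conversely, suppose (1) holds in the induced module. Write $m_i=\sum_{x\in S_i}x\otimes u_{i,x}$, where $S_i$ is a finite set of representatives of distinct cosets and $u_{i,x}\ne0$. Fix $x_1\in S_1$.

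Let $J$ be the set of $i$ for which some $x_i\in S_i$, necessarily unique, satisfies $g_i(n)x_iH=g_1(n)x_1H$. After passing to a subsequence, $J$ and the $x_i$ do not depend on $n$. The component of (1) at this coset gives
$$\sum_{i\in J}h_i(n)u_{i,x_i}=0,\qquad h_i(n)=(g_1(n)x_1)^{-1}g_i(n)x_i\in H.$$
This is a divergent relation of length at most $r$.

(c) Along a subsequence, $g_i(n)=h_i(n)x_i$ with $h_i(n)\in H$ and $x_i$ fixed. Then $\sum h_i(n)(x_im_i)=0$ is a divergent relation over $H$. ∎

We need the following theorem of Evertse, Schlickewei and Schmidt [ESS].

> Let $K$ be a field of characteristic zero, let $A\le K^\times$ have finite rank, and let $c_1,\dots,c_s\in K^\times$. Then $c_1a_1+\dots+c_sa_s=1$ has only finitely many solutions in $A^s$ for which no nonempty subsum vanishes.

For $A=\mathbb Z^d$, the next lemma is due to Schmidt and Ward [SW] and Schmidt [S, §27]. We include a proof because $\mathbb ZA$ need not be Noetherian.

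**Lemma 2.2.** *Let $A$ be torsion-free abelian of finite rank. An $A$-module $M$ is good if and only if*

- **(i)** *no $a\ne1$ fixes a nonzero element of $M$, and*
- **(ii)** *$M[p]$ is torsion-free over $\mathbb F_pA$ for every prime $p$.*

*Proof.* If (i) fails, then $a^nm-m=0$ is a divergent relation. If a nonzero $f=\sum c_ia_i\in\mathbb F_pA$ kills a nonzero $m\in M[p]$, then
$$f^{p^n}m=\sum a_i^{p^n}(c_im)=0$$
is a divergent relation.

Now assume (i) and (ii), and suppose (1) holds. Put $R=\mathbb ZA$ and $N=\sum Rm_i$. Choose a prime ideal $\mathfrak p$ minimal over $\operatorname{Ann}N$. Then $N_{\mathfrak p}\ne0$.

Every finitely generated ideal $J\subset\mathfrak p$ acts nilpotently on $N_{\mathfrak p}$, so it kills a nonzero element there. Clearing denominators, we see that $J$ kills a nonzero element of $N$. Hence (i) gives $a-1\notin\mathfrak p$ for $a\ne1$. Likewise, (ii) shows that if $\mathfrak p$ contains a prime number $p$, then $\mathfrak p=pR$.

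Let $K=\operatorname{Frac}(R/\mathfrak p)$. By Nakayama's lemma, $N\otimes_RK\ne0$. So there is an $R$-linear map $N\to K$ that is nonzero on some $m_i$. Therefore $K$ has a divergent relation.

If $\mathfrak p=pR$, clearing denominators gives a divergent relation in $\mathbb F_pA=\operatorname{ind}_1^A\mathbb F_p$. This contradicts Lemma 2.1(b).

Otherwise $K$ has characteristic zero and $A$ embeds in $K^\times$. Take a divergent relation in $K$ of least length. Each proper nonempty subsum vanishes for only finitely many $n$. Dividing by minus the first term gives infinitely many solutions of a unit equation with no vanishing subsum, contradicting [ESS]. ∎

## 3. Reduction to abelian subgroups

Throughout this section, $\Gamma$ is torsion-free nilpotent of finite rank, with centre $Z$.

**Theorem 3.1.** *A $\Gamma$-module that is good over every abelian subgroup is good.*

We use three standard facts about such groups (see [LR]). Roots are unique. Every subgroup contains a finitely generated subgroup of the same rank. If $H\le\Gamma$ has full rank, every element of $\Gamma$ has a positive power in $H$. The first and third facts imply that the centralizer of a subgroup of full rank is $Z$.

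### The map $\beta$

Fix a nonprincipal ultrafilter on $\mathbb N$. "Almost all" refers to this ultrafilter. For a group or module $S$, let ${}^*S$ be the set of sequences in $S$ modulo equality for almost all $n$. We embed $S$ in ${}^*S$ by constant sequences.

Put $G={}^*\Gamma$. For a $\Gamma$-module $M$, define the $G$-homomorphism
$$\beta_M:\operatorname{ind}_\Gamma^GM=\bigoplus_{g\Gamma\in G/\Gamma}g\otimes M\longrightarrow{}^*M,\qquad g\otimes m\longmapsto gm.$$

**Lemma 3.2.** *$M$ is good if and only if $\beta_M$ is injective.*

*Proof.* An element $g\in G$ lies outside $\Gamma$ if and only if, for every finite $F\subset\Gamma$, we have $g(n)\notin F$ for almost all $n$. A divergent relation therefore gives a nonzero element $\sum g_i\otimes m_i$ of the kernel.

Conversely, take a nonzero element of the kernel, written with distinct cosets $g_i\Gamma$ and nonzero $m_i$. Exhaust $\Gamma$ by increasing finite sets $F_k$. For each $k$, choose $n_k$ such that $\sum g_i(n_k)m_i=0$ and $g_i(n_k)^{-1}g_j(n_k)\notin F_k$ for all $i\ne j$. This gives a divergent relation. ∎

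Let $1=Z_0\le Z_1=Z\le\dots\le Z_c=\Gamma$ be the upper central series, and put $G_i={}^*Z_i\,\Gamma$. Since $[{}^*Z_{i+1},G]\subset{}^*Z_i$, we have
$$\Gamma=G_0\trianglelefteq G_1\trianglelefteq\dots\trianglelefteq G_c=G.\tag{2}$$

**Lemma 3.3.** *If $g\in G\setminus G_1$, then $\Gamma\cap g\Gamma g^{-1}$ has smaller rank than $\Gamma$.*

*Proof.* Otherwise choose $\gamma_1,\dots,\gamma_s$ in this intersection that generate a subgroup of full rank. Each $\delta_j=g^{-1}\gamma_jg$ lies in $\Gamma$. Hence, for almost all $n$,
$$g(n)^{-1}\gamma_jg(n)=\delta_j\qquad(1\le j\le s).$$
Fix one such index $n_0$. For almost all $n$, the element $g(n)g(n_0)^{-1}$ centralizes every $\gamma_j$, so it lies in $Z$. Thus $g\in{}^*Z\,\Gamma=G_1$, a contradiction. ∎

A submodule is *essential* if it has nonzero intersection with every nonzero submodule. Recall that a direct sum of essential inclusions is essential.

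**Lemma 3.4.** *If $M'$ is essential in $M$, then $\operatorname{ind}_\Gamma^GM'$ is an essential $G$-submodule of $\operatorname{ind}_\Gamma^GM$.*

*Proof.* By (2), it suffices to treat induction of an essential inclusion $U'\subset U$ from $H$ to $H'$, where $H\trianglelefteq H'$. Each summand $x\otimes U$ is then an $H$-module, and $x\otimes U'$ is essential in it. So the induced inclusion is essential already over $H$. ∎

We will also use the following observation.

**Minimal support.** Let $W$ be a nonzero submodule of a direct sum of modules $\bigoplus U_j$. Choose a nonzero element of $W$ whose support $S$ has least size. Let $W_S$ be the submodule of elements of $W$ supported in $S$. Then $W_S\ne0$, and the projection $W_S\to U_j$ is injective for every $j\in S$.

### Separating the translates

Put $V_i=\operatorname{ind}_\Gamma^{G_i}M$, so that $V_1\subset\dots\subset V_c=\operatorname{ind}_\Gamma^GM$.

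**Proposition 3.5.** *Suppose $M$ is good over every subgroup of smaller rank than $\Gamma$, but has no nonzero good $\Gamma$-submodule. Then every nonzero $G$-submodule of $V_c$ has nonzero intersection with $V_1$.*

*Proof.* As a $\Gamma$-module, $V_c=V_1\oplus Y$, where $Y$ is the sum of the $g\otimes M$ with $g\notin G_1$.

Since ${}^*Z$ is central, $V_1$ is a direct sum of copies of $M$. By minimal support, $V_1$ has no nonzero good $\Gamma$-submodule.

On the other hand, $Y$ is good. To see this, group its summands into $\Gamma$-orbits. This writes $Y$ as a direct sum of modules
$$\operatorname{ind}_H^\Gamma(g\otimes M),\qquad H=\Gamma\cap g\Gamma g^{-1},\quad g\notin G_1.$$
The $H$-module $g\otimes M$ is the restriction of $M$ to $g^{-1}Hg\le\Gamma$, transported by conjugation. By Lemma 3.3 this subgroup has smaller rank than $\Gamma$, so $g\otimes M$ is good over $H$. By Lemma 2.1, $Y$ is good. Consequently,
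$$\text{no nonzero $\Gamma$-module embeds in both $V_1$ and $Y$.}\tag{3}$$

We now prove, by induction on $i\ge1$, that every nonzero $G_i$-submodule of $V_i$ has nonzero intersection with $V_1$. The case $i=1$ is trivial.

Let $W$ be a nonzero $G_{i+1}$-submodule of
$$V_{i+1}=\bigoplus_{xG_i\in G_{i+1}/G_i}xV_i.$$
By (2), this is a direct sum of $G_i$-modules. Choose a minimal support $S$. After translating by an element of $G_{i+1}$, we may assume that $S$ contains the trivial coset.

The projection of $W_S$ to $V_i$ is injective, and its image is a nonzero $G_i$-submodule. By induction, the preimage $W'\subset W_S$ of $V_1$ is nonzero. It is a $\Gamma$-module that embeds in $V_1$.

If $S$ contained another coset $xG_i$, then $W'$ would also embed in $xV_i\subset Y$, contrary to (3). So $S$ consists of the trivial coset alone, and $W'\subset W\cap V_1$. ∎

### Proof of Theorem 3.1

We use induction on the rank, the case of the trivial group being clear. Thus $M$ and all its submodules are good over every subgroup of smaller rank.

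*Step 1: every nonzero submodule $N\subset M$ contains a nonzero good submodule.* Suppose not. Then $N$ itself is not good, so $\ker\beta_N\ne0$. Proposition 3.5, applied to $N$, gives a nonzero element of $\ker\beta_N$ in $\operatorname{ind}_\Gamma^{G_1}N$.

Write this element as $\sum z_j\otimes m_j$, where the $m_j$ are nonzero and the $z_j\in{}^*Z$ lie in distinct cosets of $Z$. Then $\sum z_jm_j=0$. By Lemma 3.2 for the group $Z$, the module $N$ is not good over $Z$. This contradicts the hypothesis.

*Step 2: $M$ is good.* By Zorn's lemma, choose a maximal family of nonzero good submodules whose sum $M'$ is direct. Then $M'$ is good, and by Step 1 it is essential in $M$.

The restriction of $\beta_M$ to $\operatorname{ind}_\Gamma^GM'$ is $\beta_{M'}$ followed by the inclusion ${}^*M'\subset{}^*M$, so it is injective. Lemma 3.4 now gives $\ker\beta_M=0$. ∎

## 4. Theorems 1 and 2, and applications

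**Proof of Theorem 2.** Conditions 1 and 2 are equivalent by Theorem 3.1 and Lemma 2.1(a). Since $\Gamma$ is torsion-free, mixing means that nonzero elements of $M$ have trivial stabilizers. Conditions 2 and 3 are therefore equivalent by Lemma 2.2. ∎

Combining Theorem 3.1 with Lemmas 2.2 and 2.1(c) also gives:

> **(∗)** If $\Gamma$ is as in Theorem 1, then every $\mathbb Z$-torsion-free $\Gamma$-module whose nonzero elements have finite stabilizers is good.

**Proof of Theorem 1.** Suppose the action on $X$ is mixing but not mixing of all orders. By the Peter–Weyl theorem, the failure is witnessed by matrix coefficients of irreducible representations. So there are nontrivial irreducible representations $\pi_1,\dots,\pi_r$, with $r\ge2$, and a divergent sequence such that
$$\bigotimes_{i=1}^r\pi_i\circ g_i(n)^{-1}\tag{4}$$
has a nonzero invariant vector for all $n$.

If every $\pi_i$ is one-dimensional, this is a divergent relation in $\operatorname{Hom}(X,\mathbb T)$. That module is torsion-free by connectedness, and its nonzero elements have finite stabilizers by mixing. This contradicts (∗).

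So assume $\dim\pi_1>1$. Let $\Sigma_i$ be the set of closed normal subgroups $L\supset\ker\pi_i$ for which $X/L$ is a nonabelian simple Lie group with trivial centre. These subgroups correspond to the simple ideals of the Lie algebra of $\pi_i(X)$. Hence each $\Sigma_i$ is finite, and $\Sigma_1$ is nonempty. Fix $L\in\Sigma_1$.

If two closed normal subgroups are not contained in $L$, both map onto $X/L$. Their commutator subgroup, and hence their intersection, is then not contained in $L$. The same holds for every translate of $L$.

The invariant vector in (4) embeds the dual of the first factor in the tensor product of the others. Therefore
$$g_1(n)L\supset g_1(n)\ker\pi_1\supset\bigcap_{i>1}g_i(n)\ker\pi_i.$$
By the preceding paragraph, $g_i(n)^{-1}g_1(n)L\in\Sigma_i$ for some $i>1$. Along a subsequence, both $i$ and this element of $\Sigma_i$ are constant. Thus the stabilizer of $L$ in $\Gamma$ is infinite.

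This stabilizer fixes the character of the adjoint representation of $X/L$, which is a nonconstant continuous function on $X$. This contradicts mixing. ∎

**Corollary 4.1.** *Let $\Gamma$ be torsion-free nilpotent of finite rank, and let $f\in\mathbb Z\Gamma$. If the principal action dual to $M=\mathbb Z\Gamma/\mathbb Z\Gamma f$ is mixing, then it is mixing of all orders.*

*Proof.* If $f=0$, then $M[p]=0$. Otherwise right multiplication by $f$ is injective on $\mathbb Z\Gamma$, because $\Gamma$ is orderable. The snake lemma then identifies $M[p]$ with the kernel of right multiplication by $f$ on $\mathbb F_p\Gamma$. This is a submodule of a free $\mathbb F_pA$-module for each abelian $A\le\Gamma$. Apply Theorem 2. ∎

**Corollary 4.2.** *Let $\Gamma=\langle x,y,z\mid z\text{ central},\ yx=xyz\rangle$, and let $C=\mathbb Z$ or $\mathbb F_p$. The shift action on*
$$\{\xi\in\widehat C^{\,\Gamma}:\ \xi_\gamma+\xi_{\gamma x}+\xi_{\gamma y}=0\text{ for all }\gamma\}$$
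*is mixing of all orders.*

*Proof.* The dual module is $M=C\Gamma/C\Gamma f$, where $f=1+x+y$. Put $k=\operatorname{Frac}C[z]$. Let $x$ and $z$ act on $k(x)$ by multiplication, and set
$$(y\phi)(x)=-(1+x)\phi(zx).$$
This defines a $\Gamma$-module in which $f\cdot1=0$.

Suppose $u\in C\Gamma$ kills $1$. For large $N$, division by $f$, which is monic in $y$, gives $y^Nu=vf+\rho$ with $\rho\in C[x^{\pm1},z^{\pm1}]$. Applying this to $1$ gives $\rho=0$. Hence $M$ embeds in $k(x)$.

Every abelian subgroup $A$ lies in some $\langle g,z\rangle$, where $g=x^ay^b\ne1$ and $b\ge0$. An eigenvector of $g$ in $\bar k(x)$ would satisfy
$$(-1)^bx^a\prod_{j=0}^{b-1}(1+z^jx)\,\phi(z^bx)=\lambda\phi(x),\qquad\lambda\in\bar k^\times.$$
Counting zeros minus poles in $\bar k^\times$ gives $b=0$, and then $a=0$, which is excluded. So every nonzero polynomial in $g$ over $k$ acts injectively. Hence $M$ is torsion-free over $CA$, which gives condition 3 of Theorem 2. ∎

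The finiteness theorem for unit equations also extends to nilpotent groups.

**Corollary 4.3.** *Let $R$ be a possibly noncommutative ring of characteristic zero without zero divisors. Let $\Gamma\le R^\times$ be as in Theorem 1, and let $c_1,\dots,c_s\in R$. Then $\gamma_1c_1+\dots+\gamma_sc_s=1$ has only finitely many solutions in $\Gamma^s$ for which no nonempty subsum vanishes.*

*Proof.* By (∗), $R$ is good. The proof of Lemma 3.2 uses only that $\Gamma$ is countable, so $\beta_R$ is injective. An infinite sequence of distinct solutions defines $g_1,\dots,g_s\in{}^*\Gamma$, not all in $\Gamma$, with $\sum g_i\otimes c_i=1\otimes1$. The component at a coset $g_j\Gamma\ne\Gamma$ gives a subsum that vanishes for almost all $n$. ∎

## 5. Proof of Theorem 3

By Lemma 2.1(b), we may take $\Gamma=A\rtimes\langle t\rangle$, where $t$ acts by $\tau$. Write $A$ multiplicatively. The group $\Gamma$ acts on the set $A$ by $(at^n)\cdot b=a\tau^n(b)$, and hence on $\mathbb ZA$.

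Let $I\subset\mathbb ZA$ be the augmentation ideal and put $M=I^k$, taking $k=1$ if $A$ has torsion. This is a $\mathbb Z$-torsion-free $\Gamma$-module. We show that
$$k+2\le\ell(M)\le2k+2.$$

**Lower bound.** Every nonzero $m=\sum c_aa\in M$ has at least $k+1$ points in its support. For $k=1$ this is clear. For torsion-free $A$, choose a homomorphism $\lambda:A\to\mathbb Q$ that is injective on the support. The ring homomorphism $a\mapsto e^{\lambda(a)T}\in\mathbb Q[[T]]$ sends $I^k$ into $(T^k)$. Thus $\sum c_a\lambda(a)^j=0$ for $0\le j<k$, and the Vandermonde determinant gives the claim.

Only the identity of $\Gamma$ fixes two distinct points $b,b'\in A$. Indeed, if $at^n$ fixes both, then $\tau^n$ fixes $b^{-1}b'$, so $n=0$ and $a=1$. Hence, for finite sets $S,S'\subset A$, only finitely many $g\in\Gamma$ satisfy $|gS\cap S'|\ge2$.

In a divergent relation (1), the supports of any two terms therefore share at most one point when $n$ is large. Each of the at least $k+1$ points in the support of the first term must occur in another term. So $r\ge k+2$.

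**Upper bound.** Choose $u\in A\setminus\{1\}$. Put $m=(1-u)^k$, $v_n=\tau^n(u)$ and $c_j=(-1)^j\binom kj$. Commutativity of $\mathbb ZA$ gives
$$(1-v_n)^k\,m=(1-u)^k\,(t^n\cdot m).$$
Expanding, we obtain
$$\sum_{j=0}^k v_n^j\cdot(c_jm)+\sum_{j=0}^k u^jt^n\cdot(-c_jm)=0.$$

This relation is divergent. Quotients of group elements within the first sum are $\tau^n(u^{j-i})$, and those within the second are $\tau^{-n}(u^{j-i})$. For $i\ne j$ they leave every finite set, because $u^{j-i}\ne1$ is not periodic. Quotients between the two sums have $t$-exponent $\pm n$. ∎

## 6. Proof of Theorem 4

All assertions that a group has SW follow from Theorem 1. For the converses, note that SW passes to subgroups, by Lemma 2.1(b).

**(a)** Let $\Gamma$ be torsion-free nilpotent of infinite rank. A maximal abelian normal subgroup $A$ is its own centralizer. If $A$ had finite rank, then $\Gamma/A$ would embed in a unipotent subgroup of $\mathrm{GL}(A\otimes\mathbb Q)$, and $\Gamma$ would have finite rank. So $\Gamma$ contains a free abelian group of infinite rank, which is isomorphic to $\mathbb Q_{>0}^\times$.

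As observed in [MW], this group fails SW. It acts freely on $\mathbb Q\setminus\{0\}$, and $(n+1)-n-1=0$ is a divergent relation.

**(b)** We adapt Milnor's argument [Mi]. Assume $\Gamma$ has SW, and let $B$ be the abelian normal subgroup. After passing to finite index, we may assume $\Gamma/B$ is nilpotent.

Fix $t\in\Gamma$ and $b\in B$. Let $B_0$ be the $\mathbb Z[T^{\pm1}]$-module generated by $b$, where $T$ acts as conjugation by $t$. Suppose an associated prime $\mathfrak p$ of $B_0$ contains no $T^n-1$ with $n\geq1$. Then $B_0$ has a submodule $A\cong\mathbb Z[T^{\pm1}]/\mathfrak p$ with no nonzero periodic element. No power $t^n$ with $n\ne0$ centralizes $A$, so $\langle A,t\rangle=A\rtimes\mathbb Z$. This contradicts Theorem 3.

Hence the finitely many associated primes of $B_0$ contain a common $T^n-1$. It follows that
$$(T^n-1)^sb=0\quad\text{for some }n,s\ge1.\tag{5}$$
In particular, $B_0$ is finitely generated as an abelian group.

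The group $\Gamma/B$ is finitely presented, so $B$ is generated by the conjugates of a finite set. Also $\Gamma/B$ is a product $\langle t_1\rangle\cdots\langle t_d\rangle$ of cyclic subgroups. Applying (5) successively to $t_d,\dots,t_1$ shows that $B$ is finitely generated.

Let $\bar B=B/B_{\rm tors}$. Pass to the finite-index subgroup of $\Gamma$ that acts trivially on $B_{\rm tors}$ and on $\bar B/3\bar B$. By (5), each eigenvalue $\zeta$ of each element on $\bar B$ is a root of unity. Moreover, $(\zeta-1)/3$ is an algebraic integer all of whose conjugates have modulus less than one. Thus $\zeta=1$.

By Kolchin's theorem, $B$ has a finite invariant series on whose factors this subgroup acts trivially. Since its quotient by $B$ is nilpotent, the subgroup is nilpotent.

**(c)** Suppose all quotients of $\Gamma$ have SW. If $\Gamma$ has a solvable normal subgroup $S$ of finite index, then (b) shows inductively that $\Gamma/S^{(j)}$ is virtually nilpotent for every term $S^{(j)}$ of the derived series. So $\Gamma$ is virtually nilpotent.

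By the Tits alternative [T], a finitely generated linear group is virtually solvable or contains the free group $F_2$. It remains to recall why $F_2$ fails SW (compare [BeG]). Embed it in $\mathrm{SL}_2(\mathbb Z)$ with all nonidentity elements hyperbolic. It then acts freely on $\mathbb Z^2\setminus\{0\}$. If $g(n)$ are distinct conjugates of an element of trace $s$, the Cayley–Hamilton identity
$$g(n)^2m-g(n)(sm)+m=0$$
is a divergent relation for any $m\ne0$. ∎

**Remark.** These results do not classify all polycyclic groups with SW. For example, they leave open the extension of the Heisenberg group by an automorphism that is hyperbolic modulo the centre.
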